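\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ell}{\mathcal{E}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}

\begin{document}

\title{Complex cones and a converse to Ruelle's analyticity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
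The top Lyapunov exponent of a random product of linear maps is known to depend analytically on these maps when they contract a real or complex cone. We prove the converse for independent products. For bounded random matrices of any size, real or complex, the exponent is real analytic under bounded perturbations if and only if the matrices strictly preserve a linearly convex complex cone. The same holds for compact families of approximable operators on a Banach space, and we determine the largest ball on which the exponent is analytic. We also prove that the sum of the first $j$ exponents of an invertible product is analytic if and only if the product is dominated of index $j$. No irreducibility, simplicity or entropy assumption is needed.
\end{abstract}

{AMS Subject classification codes (2020): 37H15, 37D30, 47B65, 60B20.}

\section{Introduction}

In \cite{Rue79}, Ruelle proved that the top Lyapunov exponent of a product of matrices is a real analytic function of the matrices, provided that they strictly preserve a family of convex cones. This is a random version of the analyticity of the Perron-Frobenius eigenvalue. It was extended to Banach spaces by Dubois \cite{Dub08}, and to complex operators by Rugh \cite{Rugh10} by means of complex cones; see also the recent work of Cai, Duarte and Klein \cite{CDK26}. In \cite{Dub09}, Dubois singled out the {\em linearly convex} complex cones, which are the complements of unions of complex hyperplanes, and gave them a projective metric obeying the contraction principle of Birkhoff \cite{Bir57}.

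For a single operator the method of cones loses nothing, since every spectral gap comes from a complex cone \cite{Rugh10}. In this paper we ask the same question for random products: does analyticity of the exponent force the existence of a cone?

If the perturbations may depend on the whole random sequence, then by Bochi and Viana \cite{BV05} even continuity forces the Oseledets splitting to be dominated or trivial. Independent products behave very differently. Their exponents are always continuous in the invertible case \cite{AEV23}. They are in general H\"older continuous, and they are smooth in certain families of absolutely continuous laws \cite{LeP89}. A simple top exponent is even analytic with respect to the probability weights, with no cone at all (\cite{Per91}, see also \cite{ADM26}). The obstructions we know of concern $SL_2(\R)$. They go back to an example of Halperin \cite{ST85}, and Bezerra and Duarte \cite{BD22} have shown that a finitely supported law with positive exponent which is not uniformly hyperbolic has H\"older regularity at most the ratio of its entropy to its exponent. These arguments count eigenvalues of self-adjoint Schr\"odinger operators. For holomorphic families of representations, pluriharmonicity of the exponent has been related to stability in \cite{DD12} and \cite{MB20}.

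Let $\K=\R$ or $\C$, and let $V$ be a Banach space over $\K$ of dimension at least $2$. We write $V_\C$ for $V$ if $\K=\C$, and for its complexification otherwise. A {\em random operator} is an element $A$ of the space $L^\infty=L^\infty([0,1],\mathcal{L}(V))$ of bounded strongly measurable functions. Its top exponent is
$$ L_1(A)=\lim_{n\to\infty}\frac1n\,\E\log\|A(\omega_n)\cdots A(\omega_1)\|, $$
where the $\omega_i$ are independent and uniform in $[0,1]$. We denote by $K$ the essential range of $A$, and by $U_\epsilon$ the open $\epsilon$-neighbourhood of $K$ in $\mathcal{L}(V)$. A function on an open subset of $L^\infty$ is {\em real analytic} if it is locally the sum of a normally convergent real power series. An operator is {\em approximable} if it is a norm limit of operators of finite rank. Our main result is the following. Its assumption on $K$ is automatic in finite dimension.

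\begin{theorem}\label{th-main}
Suppose that $K$ is a compact set of approximable operators. The following are equivalent.
\begin{itemize}
\item[(i)] $L_1$ is real analytic in a neighbourhood of $A$.
\item[(ii)] There exist $u\in V$, $f\in V'$ and $\epsilon>0$ such that
$$ \langle f,g_n\cdots g_1u\rangle\neq0\quad\text{for all } n\geq0 \text{ and } g_1,\dots,g_n\in U_\epsilon. $$
\item[(iii)] There exist a linearly convex complex cone $C\subset V_\C$ and $\rho>0$ such that
$$ B(gx,\rho\|x\|)\subset C\quad\text{for all } g\in K \text{ and } x\in C. $$
\end{itemize}
Moreover, $L_1$ is real analytic on the ball $B(A,\epsilon)$ if and only if (ii) holds with this value of $\epsilon$.
\end{theorem}

Thus, in the language of Lee and Yang, analyticity is equivalent to the absence of zeros. For $\K=\C$, the proof also shows that $L_1$ is pluriharmonic wherever it is real analytic. Real convex cones would not suffice in (iii), because uniformly hyperbolic subsets of $SL_2(\R)$ may require several intervals \cite{ABY10}.

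There is a similar statement for the other exponents. For $V=\K^d$ and $1\leq j<d$, let $L_j(A)=L_1(\Lambda^jA)$ be the sum of the first $j$ exponents. A compact set $K\subset GL_d(\K)$ is {\em dominated of index $j$} if the singular values of the products of $n$ elements of $K$ satisfy $s_{j+1}/s_j\leq c\,\tau^n$, for some $c>0$ and $\tau<1$.

\begin{theorem}\label{th-dom}
Suppose that $K\subset GL_d(\K)$. Then $L_j$ is real analytic in a neighbourhood of $A$ if and only if $K$ is dominated of index $j$.
\end{theorem}

In both theorems, the sufficiency of the cone condition is essentially due to the authors quoted above, and what is new is its necessity. It matters that all bounded perturbations are allowed: the spectral radius of a single real matrix is analytic near a rotation of the plane by $\pi/2$, where there is no cone. We do not decide what happens if one only moves the atoms of a law with two or more atoms, nor whether $C^\infty$ regularity already forces a cone.

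The proof goes as follows. Section \ref{sect-cones} contains the easy implications. In section \ref{sect-var} we differentiate the exponent with respect to the law. This gives a function $G$ on $GL_d(\K)$, which is analytic near the support of the law if the exponent is analytic. The main step, in section \ref{sect-prop}, is to show that this analyticity spreads to the whole semigroup generated by the support, with no loss on the radius of convergence. The difficulty is that $G(B)$ is only an {\em average} of the values $G(gB)$, whose singularities could cancel. We separate the terms of the average by using the noncommutativity of the affine group. In sections \ref{sect-semi} and \ref{sect-gap} we show that, if some product has no spectral gap, then a certain explicit power series with radius of convergence $2$ must be entire. The theorems are deduced in section \ref{sect-proofs}.

\section{Invariant complex cones}\label{sect-cones}

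\begin{definition}
Following \cite{Dub09}, we call {\em linearly convex complex cone} a non-empty set of the form
$C=\{x\in V_\C:\ \forall\phi\in S,\ \langle\phi,x\rangle\neq0\}$, with $S\subset V_\C'$ non-empty. Its {\em dual complement} $C'$ is the set of all the functionals which do not vanish on $C$.
\end{definition}

By the Hahn-Banach theorem, for $x\neq 0$ the vectors $hx$ with $\|h\|<\rho$ fill the ball $B(0,\rho\|x\|)$. So (iii) means that $C$ is preserved by all the complex operators at distance less than $\rho$ from $K$. In this section, $K$ is only assumed bounded.

\begin{proposition}\label{prop-cone}
Conditions (ii) and (iii) are equivalent.
\end{proposition}

\begin{proof}
If (iii) holds, we take any $u\in C$ and $f\in C'$ when $\K=\C$. When $\K=\R$ we need them to be real. Fix $g\in K$. By Remark \ref{rem-contr} below, $g$ has a spectral gap, with leading eigenvector $u\in C$. Since $g$ is real, its leading eigenvalue is real, and we may take $u$ and the dual eigenvector $f$ real. For $\phi\in C'$, suitable multiples of $\phi\circ g^n\in C'$ converge to $f$. So (\ref{eq-inner}) below holds for $f$ as well, which gives $f\in C'$. This proves (ii).

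Assume (ii), and let $S$ be the set of all $f\circ g_n\cdots g_1$ with $n\geq 0$ and $g_i\in U_\epsilon$. If $\K=\C$, the cone defined by $S$ contains $u$ and is preserved by $U_\epsilon$, which is (iii).

If $\K=\R$, it is now enough to prove (ii) for small complex perturbations. We use the canonical complexification of \cite{Rugh10}. Let $C_1$ be the set of nonzero complex multiples of the vectors $z=x+iy$ such that $\langle\phi,x\rangle\langle\phi,y\rangle>0$ for all $\phi\in S$. Take such a $z$, let $g\in K$, and put $M=\sup_K\|g\|$. Since $\phi\circ(g+h)\in S$ for real $h$ with $\|h\|<\epsilon$, we have
$$ \epsilon\|\phi\|\|x\|\leq|\langle\phi,gx\rangle|\leq M\|\phi\|\|x\|, $$
and the same for $y$. So, up to sign, the numbers $\langle\phi,gz\rangle$, $\phi\in S$, lie in a sector of the first quadrant of angle at most $\pi/2-2\arctan(\epsilon/M)$, and their moduli are at least a constant times $\|\phi\|\|z\|$. If $h$ is a complex operator of norm less than a constant depending on $\epsilon$ and $M$, the numbers $\pm\langle\phi,(g+h)z\rangle$ are still nonzero and lie in a sector of angle less than $\pi/2$. Hence $(g+h)z\in C_1$. Finally $u\in C_1$, and $f$ does not vanish on $C_1$.
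\end{proof}

\begin{remark}\label{rem-contr}
Under (iii), we have for $g\in K$, $x\in C$ and $\phi\in C'$
\begin{equation}\label{eq-inner}
\rho\|\phi\|\|x\|\leq|\langle\phi,gx\rangle|\leq M\|\phi\|\|x\|,\qquad M=\sup_K\|g\|.
\end{equation}
So $C$ is proper and of bounded aperture. Recall that the metric of \cite{Dub09} is
$$ \delta_C(x,y)=\sup_{\phi,\psi\in C'}\log\left|\frac{\langle\phi,y\rangle\langle\psi,x\rangle}{\langle\phi,x\rangle\langle\psi,y\rangle}\right|. $$
By (\ref{eq-inner}), $gC$ has diameter at most $2\log(M/\rho)$. By Theorem 2.3 and Example 1 of \cite{Dub09}, each $g\in K$ contracts $\delta_C$ by the factor $(M-\rho)/(M+\rho)$ and has a spectral gap. Its leading eigenvector lies in $\overline{C}$, hence in $C$ by (iii).
\end{remark}

\begin{proposition}\label{prop-ruelle}
If (iii) holds, then $L_1$ is the real part of a holomorphic function in a neighbourhood of $A$ in $L^\infty([0,1],\mathcal{L}(V_\C))$.
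\end{proposition}

\begin{proof}
Fix $u\in C$ and $f\in C'$ of norm $1$. The operators within $\rho/2$ of $K$ satisfy (iii) and (\ref{eq-inner}) with $\rho/2$ and $M'=M+\rho/2$. Let $w=w'g_1$ be a product of $n\geq2$ of them. Then $(\rho/2)^n\leq|\langle f,wu\rangle|\leq M'^n$. If $\|y\|<\rho/2$, then $g_1u+\zeta y\in C$ for $|\zeta|\leq1$, so that $|\langle f,w'y\rangle|\leq|\langle f,wu\rangle|$. By (\ref{eq-inner}), $\|\cdot\|\leq(2M'/\rho)|\langle f,\cdot\rangle|$ on $w'C$. Applying this to $wu$ and $wu+w'y$, we see that $\|w\|$ is at most a constant times $|\langle f,wu\rangle|$.

Thus, on $B(A,\rho/2)$, $L_1$ is the bounded pointwise limit of the real parts of the holomorphic functions $n^{-1}\E\log\langle f,wu\rangle$, which we normalize to be real at $A$. By the Schwarz integral formula on complex lines through $A$, these functions converge boundedly on $B(A,\rho/4)$. Their limit is holomorphic.
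\end{proof}

\section{Variations of the law}\label{sect-var}

In this section and the next one, $V=\K^d$ and $L=L_j$. We suppose that $A$ takes finitely many invertible values $A_i$, with probabilities $p_i>0$, and that $L$ is real analytic near $A$. From now on, the letter $C$ denotes constants.

We identify the space of matrices with $\R^D$. Then $L$ has a bounded holomorphic extension to a ball around $A$ in $L^\infty([0,1],\C^D)$. For $\kappa>1$, let $\Ell_\kappa\subset\C$ be the interior of the ellipse with foci $\pm1$ and sum of semi-axes $\kappa$. We choose $\eta>0$ so small that the cubes $Q_i=A_i+[-\eta,\eta]^D$ are disjoint subsets of $GL_d(\K)$, and that this ball contains $A+H$ whenever $H$ takes its values in $\eta\,\Ell_2^D$. Put $Q=\bigcup Q_i$.

Let $\mu_i=\rho_i(g)dg$ be a smooth probability supported in the interior of $Q_i$, with $\rho_i(A_i)>0$, and such that for every $\zeta>0$
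\begin{equation}\label{eq-gevrey}
\sup|\partial^\alpha\rho_i|\leq C_\zeta^{m}\,m^{(1+\zeta)m},\qquad|\alpha|=m\geq1.
\end{equation}
Such functions exist (\cite{Hor90}, Theorem 1.3.5). Our reference law is $\mu=\sum p_i\mu_i$, and $S$ denotes its support.

A point of the Grassmannian of $j$-planes is represented by a $d\times j$ matrix $u$ with orthonormal columns, and $f$ stands for the transpose of such a matrix. We write $du$, $df$ for the rotation invariant probabilities. We use the following classical facts (see \cite{BQ16}, Chapters 4 and 10). A compactly supported law $\mu'$ on $GL_d(\K)$ whose support has non-empty interior has a unique stationary probability $\nu$ on the Grassmannian, and $L(\mu')=\iint\log\|\Lambda^j(gu)\|\,d\nu(u)\,d\mu'(g)$.

Let $g_*\varphi$ be the density of the image of $\varphi(u)du$ under $g$, and $P_\sigma\varphi=\int g_*\varphi\,d\sigma(g)$ for a complex measure $\sigma$ on $Q$. For a rotation $r$ we have $P_{\mu_i}\varphi(ru)=\int g_*\varphi(u)\rho_i(rg)dg$. Together with the chain rule, this gives, for $g\in Q$,
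\begin{equation}\label{eq-smooth}
\|P_{\mu_i}\varphi\|_{C^m}\leq e^{C(m+1)^2}\|\varphi\|_{C^0},\qquad
\|\partial_g^\alpha\, g_*\varphi\|_{C^m}\leq e^{C(m+|\alpha|+1)^2}\|\varphi\|_{C^{m+|\alpha|}}.
\end{equation}
The stationary probability of $\mu$ has a smooth density $\varphi_0$, and $P_\mu$ is compact on $C^0$. The positive and negative parts of a real stationary measure are stationary. So $I-P_\mu$ is injective on the continuous functions of mean zero, and has there a bounded inverse $\Res=I+P_\mu\Res$. If $\sigma$ has mass zero and small total variation, then
$$ \varphi_\sigma=\sum_{n\geq0}(\Res P_\sigma)^n\varphi_0 $$
is fixed by $P_{\mu+\sigma}$ and has integral $1$. We put
$\ell_\sigma=\iint\log\|\Lambda^j(gu)\|\varphi_\sigma(u)\,du\,d(\mu+\sigma)(g)$, and we define $\varphi^*_\sigma(f)$ and $\ell^*_\sigma$ in the same way with the transposed matrices. If $\mu+\sigma\geq\mu/2$, then $\ell_\sigma=\ell^*_\sigma=L(\mu+\sigma)$.

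\begin{definition}
For $B\in GL_d(\K)$, we set
$$ G_\sigma(B)=\iint\log|\det(fBu)|\,\varphi^*_\sigma(f)\varphi_\sigma(u)\,df\,du. $$
For $g\in Q_i$, let $\sigma_g=\delta_g-\mu_i$. For $g=(g_1,\dots,g_n)\in Q^n$, we set
$$ \Phi_n(B;g)=\partial_{z_1}\cdots\partial_{z_n}G_{z_1\sigma_{g_1}+\cdots+z_n\sigma_{g_n}}(B)\Big|_{z=0},\qquad G=\Phi_0=G_0. $$
For $N\geq1$, $\F_N$ is the family of the functions $B\mapsto\partial_g^\alpha\Phi_n(B;g)$, with $n\leq N$, $|\alpha|\leq N^2$ and $g\in Q^n$.
\end{definition}

The invariance of $\varphi^*_\sigma$ and $\varphi_\sigma$ gives
\begin{equation}\label{eq-harm}
\int G_\sigma(hB)\,d(\mu+\sigma)(h)=G_\sigma(B)+\ell^*_\sigma,\qquad
\int G_\sigma(Bh)\,d(\mu+\sigma)(h)=G_\sigma(B)+\ell_\sigma.
\end{equation}

\begin{lemma}\label{lem-apriori}
The functions $\Phi_n$ are smooth in $(B,g)$. On any compact subset of $GL_d(\K)$, we have $|\Phi|\leq e^{CN^5}$ for all $\Phi\in\F_N$.
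\end{lemma}

\begin{proof}
$\Phi_n$ is a sum of $(n+1)!$ terms $\iint\log|\det(fBu)|\psi^*(f)\psi(u)\,df\,du$. Here $\psi$ is the image of $\varphi_0$ under a product of operators $\Res P_{\sigma_{g_l}}$, the same holds for $\psi^*$, and each $g_l$ occurs exactly once. By (\ref{eq-smooth}), as long as at most $N^2$ derivatives are involved, each of the $n+2$ factors contributes at most $e^{CN^4}$. Smoothness in $B$ follows from the change of variable $u\mapsto Bu$.
\end{proof}

We will use twice the following form of Bernstein's theorem on separate analyticity. Here $\D$ is the unit disk and $J=[1/4,1/2]$.

\begin{lemma}\label{lem-cross}
There is an absolute constant $\omega>0$ with the following property. Let $F(x,z)$ be continuous on $[-1,1]^m\times\D^2$, holomorphic in $z$ and bounded by $M$. Suppose that for $z\in J^2$, $F(\cdot,z)$ has a holomorphic extension to $\Ell_\kappa^m$ bounded by $M$. Then $F$ has a holomorphic extension to $\Ell_{\kappa^\omega}^m\times(\D/2)^2$, bounded by $M(2/(1-\kappa^{-\omega}))^m$.
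\end{lemma}

\begin{proof}
Expand $F(\cdot,z)$ in products of Chebyshev polynomials. The coefficients $c_\alpha(z)$ are holomorphic, bounded by $2^mM$ on $\D^2$, and by $2^mM\kappa^{-|\alpha|}$ on $J^2$. The two constants theorem, applied to each variable in turn, bounds them by $2^mM\kappa^{-2\omega|\alpha|}$ on $(\D/2)^2$. The Chebyshev polynomial of degree $n$ is bounded by $\kappa^{\omega n}$ on $\Ell_{\kappa^\omega}$, and it remains to sum the series.
\end{proof}

The next lemma is the only place where the analyticity of $L$ is used. We write $\partial_H^k\Phi(B)$ for the $k$-th derivative at $0$ of $t\mapsto\Phi(B+tH)$, $t\in\R$.

\begin{lemma}\label{lem-base}
There is $\eta_0>0$ such that, for $B\in Q$, $\|H\|\leq\eta_0$, $k\geq1$ and $\Phi\in\F_N$,
$$ |\partial_H^k\Phi(B)|\leq e^{CN^3}2^{-k}k!. $$
\end{lemma}

\begin{proof}
Let $\mu+\sigma$ and $\mu+\sigma'$ be probabilities as above, both at least $\mu/2$. Define $G_{\sigma,\sigma'}$ like $G_\sigma$, with $\varphi^*_\sigma\varphi_{\sigma'}$ in place of $\varphi^*_\sigma\varphi_\sigma$. As in (\ref{eq-harm}), the integrals of $G_{\sigma,\sigma'}-G_{\sigma,\sigma'}(I)$ against $\mu+\sigma$ and $\mu+\sigma'$ are $\ell^*_\sigma=\ell_\sigma$ and $\ell_{\sigma'}$. So $\ell_{\sigma'}-\ell_\sigma=\int G_{\sigma,\sigma'}\,d(\sigma'-\sigma)$, and for $B\in Q_i$,
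\begin{equation}\label{eq-first}
\partial_y\,\ell_{\sigma+y\sigma_B}\big|_{y=0}=G_\sigma(B)-\int G_\sigma\,d\mu_i.
\end{equation}

Let each of $B,g_1,\dots,g_n$ vary in a fixed cube. For $T\subset\{1,\dots,n\}$, put $\sigma_T=n^{-1}\sum_{l\in T}\sigma_{g_l}$, with $\sigma_\emptyset=0$, and
$$ F_T(B,g;y,z)=\ell_{c(y\sigma_B+z\sigma_T)},\qquad y,z\in\D. $$
If $c>0$ is a small constant, $F_T$ is holomorphic in $(y,z)$ and bounded independently of $n$. For $y,z\in J$, it is the exponent of a random matrix which is equal to $B$, or to $g_l$, on fixed subsets of the corresponding sets $\{A=A_i\}$, and has conditional law $\mu_i$ on the rest of $\{A=A_i\}$. By the choice of $\eta$, Lemma \ref{lem-cross} applies, with $\kappa=2$ and $m=(n+1)D$.

By (\ref{eq-first}) and the polarization formula, $\Phi_n(B;g)$ differs by a function of $g$ alone from
$$ \frac{n^n}{c^{n+1}n!}\sum_T(-1)^{n-|T|}\,\partial_y\partial_z^nF_T(B,g;0,0). $$
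This expression is holomorphic and bounded by $C^{n+1}n^n$ on a polydisk of fixed radius around each point of $Q^{n+1}$. We conclude with Cauchy's inequalities, since $\alpha!\leq N^{2N^2}$.
\end{proof}

\section{A propagation principle}\label{sect-prop}

Let $\mathcal{N}$ be the set of the pairs $\xi=(B,H)$ such that $B$ is invertible and $X=HB^{-1}$ is nilpotent of rank one. Then $B+tH=e^{tX}B$. The group $GL_d(\K)$ acts on $\mathcal{N}$ by multiplication on both sides.

\begin{definition}
A point of $\mathcal{N}$ is {\em regular} if there exist a neighbourhood $W$ of it in $\mathcal{N}$, $\theta<1$ and $\tau>0$ such that, for all large $k$,
$$ |\partial_H^k\Phi(B)|\leq\theta^kk!\quad\text{whenever }(B,H)\in W,\ \Phi\in\F_N,\ N\leq k^\tau. $$
\end{definition}

By Lemma \ref{lem-base}, with $\tau=1/4$, a pair $(B,H)\in\mathcal{N}$ is regular if $B$ is interior to $Q$ and $\|H\|<\eta_0$. Since $G_\sigma(cB)=G_\sigma(B)+j\log c$, positive multiples of regular pairs are regular.

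\begin{theorem}\label{th-prop}
If $\xi$ is regular and $h\in S$, then $h\xi$ and $\xi h$ are regular.
\end{theorem}

\begin{proof}
By transposition, it is enough to treat $h\xi$. For $(B,H)\in\mathcal{N}$ and $s>0$, let $\Delta_s$ be the map which multiplies the image of $H$ by $s$ and is the identity on its orthogonal complement. Then $\Delta_s\Delta_{s'}=\Delta_{ss'}$ and
\begin{equation}\label{eq-dil}
\Delta_s(B+tH)=e^{stX}\Delta_sB.
\end{equation}
Let $W$, $\theta$, $\tau$ be given by the regularity of $\xi$. We choose a compact neighbourhood $W_0$ of $\xi$ and an interval $J_1=[1,s_1]$, so small that
$$ W_1=\{(\Delta_sB,\Delta_sH):\ (B,H)\in W_0,\ s\in J_1\} $$
is contained in $W$, and that $S\Delta_{s'/s}\subset Q$ for $s,s'\in J_1$ and all pairs in $W_0$. Define
\begin{gather*}
\sa(N,k)=\sup|\partial_H^k\Phi(B)|,\qquad \sbb(N,k)=\sup|\partial_{hH}^k\Phi(hB)|,\\
\scc(N,k)=\sup\Big|\int\partial_{hH}^k\Phi(hB)\,d\mu_i(h)\Big|,
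\end{gather*}
where the suprema are taken over $(B,H)\in W_1$ and $\Phi\in\F_N$, and also over $h\in S$ for $\sbb$ and over $i$ for $\scc$. We know $\sa$ and we want to estimate $\sbb$.

{\em Step 1: smoothing.} The map $h\mapsto he^{t'X}$ has Jacobian $1$, so
$$ \int\Phi(he^{(t+t')X}B)\rho_i(h)\,dh=\int\Phi(he^{tX}B)\rho_i(h-t'hX)\,dh. $$
We differentiate $m$ times in $t'$ and $k-m$ times in $t$. By (\ref{eq-gevrey}), for every $\zeta>0$,
\begin{equation}\label{eq-step1}
\scc(N,k)\leq C_\zeta^m\,m^{(1+\zeta)m}\,\sbb(N,k-m),\qquad1\leq m\leq k.
\end{equation}

{\em Step 2: separation.} We claim that for $k>N$,
\begin{equation}\label{eq-step2}
\sbb(N,k)\leq e^{CN^2}\max_{k-N\leq k'\leq k}\big(\sa(N+1,k')+\scc(N+1,k')\big).
\end{equation}
Let $n\leq N$. We differentiate the first identity of (\ref{eq-harm}) at $\sigma=0$ in the directions $\sigma_{g_0},\dots,\sigma_{g_n}$, where $g_l\in Q_{i(l)}$. Writing $g=(g_0,\dots,g_n)$, and $\hat g_l$ for the same list without $g_l$, we get
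\begin{multline}\label{eq-rec}
\sum_{l=0}^n\Phi_n(g_lB;\hat g_l)=\Phi_{n+1}(B;g)-\int\Phi_{n+1}(hB;g)\,d\mu(h)\\
+\sum_{l=0}^n\int\Phi_n(hB;\hat g_l)\,d\mu_{i(l)}(h)+(\text{a function of }g).
\end{multline}
We have to isolate the term $l=0$ on the left. Fix $(B,H)\in W_0$, $s'\in J_1$ and $h_0\in S$. The function to be estimated is
$$ Z(t;g_1,\dots,g_n)=\Phi_n\big(h_0\Delta_{s'}(B+tH);g_1,\dots,g_n\big). $$
For $s\in J_1$, we write (\ref{eq-rec}) at the point $\Delta_s(B+tH)$, with $g_0=h_0\Delta_{s'/s}\in Q$. The term $l=0$ is then $Z$, {\em whatever the value of $s$}.

For $l\geq1$, let $Y_l$ be the derivative with respect to $g_l$ along the vector field $g_l\mapsto g_lX$. By (\ref{eq-dil}), the term of index $l$ depends on $t$ and $g_l$ only through $g_le^{stX}$, so it is annihilated by $\partial_t-sY_l$. These operators commute. Hence, if we apply
$$ \mathcal{D}_s=\partial_t^{k-n}\,\partial^\alpha_{(g_1,\dots,g_n)}\prod_{l=1}^n(\partial_t-sY_l),\qquad|\alpha|\leq N^2, $$
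to (\ref{eq-rec}) and put $t=0$, the left hand side reduces to $p(s)=\mathcal{D}_sZ|_{t=0}$.

On the right, $\mathcal{D}_s$ is a sum of derivatives of order between $k-n\geq1$ and $k$ in $t$, and of order at most $N^2+N\leq(N+1)^2$ in $g$. The moduli of the coefficients add up to at most $(CN^2)^N$. The last term of (\ref{eq-rec}) disappears. So $\max_{J_1}|p|$ is bounded by the right hand side of (\ref{eq-step2}). But $p$ is a polynomial of degree at most $n$, and Chebyshev's inequality gives $|p(0)|\leq C^n\max_{J_1}|p|$. Since $p(0)=\partial_t^k\partial^\alpha Z|_{t=0}$, this proves (\ref{eq-step2}).

{\em Step 3: iteration.} Fix $0<\tau'<\min(\tau,1/6)$ and take $\zeta=\tau'/10$. Let $k$ be large and $m=\lceil k^{1-\tau'}\rceil$. We only consider indices $N\leq3k^{\tau'}$ and orders $l\in[k/3,k]$, and a hat denotes division by $\theta^ll!$, a quantity which increases with $l$ in this range. By regularity, $\hat\sa(N,l)\leq1$. We then have
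\begin{align}
\hat\sbb(N,l)&\leq e^{CN^2}\Big(1+\max_{l-N\leq l'\leq l}\hat\scc(N+1,l')\Big)&&\text{if }l\geq2k/5,\label{eq-it1}\\
\hat\scc(N,l)&\leq k^{-\tau'm/2}\,\hat\sbb(N,l-m)&&\text{if }l\geq k/2,\label{eq-it2}\\
\hat\scc(N,l)&\leq k^{\tau'k/10}&&\text{if }l<k/2.\label{eq-it3}
\end{align}
Indeed, (\ref{eq-it1}) is (\ref{eq-step2}). Inequality (\ref{eq-step1}) gives (\ref{eq-it2}) with the factor $(Cm^{1+\zeta}/k)^m$, and $(1-\tau')(1+\zeta)\leq1-9\tau'/10$. For (\ref{eq-it3}), we use (\ref{eq-step1}) to remove all the $l$ derivatives, and then Lemma \ref{lem-apriori}. This gives $\hat\scc(N,l)\leq C^ll^{\zeta l}e^{CN^5}\leq C^kk^{\tau'k/20}$.

Start from $\hat\sbb(N,k)$ with $N\leq k^{\tau'}$. Apply (\ref{eq-it1}) and (\ref{eq-it2}) alternately, until a term $\hat\scc$ of order less than $k/2$ appears, and then apply (\ref{eq-it3}). If (\ref{eq-it2}) has been used $p$ times, then $p\leq k^{\tau'}$, so the indices stay in the allowed range. Altogether, the uses of (\ref{eq-it1}) lower the order by $O(k^{2\tau'})$, so $pm\geq k/3$. Therefore
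$$ \hat\sbb(N,k)\leq e^{Ck^{3\tau'}}\big(p+1+k^{-\tau'k/6}k^{\tau'k/10}\big)=e^{o(k)}. $$
For any $\theta'\in(\theta,1)$, we get $\sbb(N,k)\leq\theta'^kk!$ for large $k$ and $N\leq k^{\tau'}$. Since $hW_0$ is a neighbourhood of $h\xi$, the theorem follows.
\end{proof}

\section{Open semigroups of matrices}\label{sect-semi}

Let $\Sigma$ be an open subsemigroup of $GL_d(\K)$. The facts we need are close to results of San Martin and Tonelli \cite{SMT95} and of Bonatti, D\'iaz and Pujals \cite{BDP03}, and the first part of the next lemma is in \cite{Ben97}, 6.1. We give direct proofs.

Denote by $\chi_1(g)\geq\dots\geq\chi_d(g)$ the moduli of the eigenvalues of $g$, and put $I(g)=\{i:\chi_i(g)=\chi_j(g)\}$. Let $|g|$ be the map which acts as multiplication by $\chi$ on the sum of the generalized eigenspaces of $g$ with eigenvalues of modulus $\chi$.

\begin{lemma}\label{lem-semi}
Let $g\in\Sigma$.
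\begin{enumerate}
\item Some positive power of $|g|$ belongs to $\Sigma$.
\item If $Y$ is a compact subset of the identity component of the centralizer of $g$, then $Yg^n\subset\Sigma$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each eigenspace of $|g|$, write $g|g|^{-1}$ as a direct sum of companion matrices. A small change of their polynomials, with coefficients in $\K$, turns the roots of each of them into distinct roots of unity. A power of the perturbed $g$ is then a power of $|g|$. For the second part, there is an open neighbourhood $O$ of $I$ in this identity component such that $Og\subset\Sigma$. Then $O^ng^n\subset\Sigma$, and the increasing open sets $O^n$ exhaust the component.
\end{proof}

\begin{proposition}\label{prop-minor}
Let $\gamma\in\Sigma$ be diagonal, with positive nonincreasing entries $\gamma_i$. Suppose that $I(\gamma)=\{a+1,\dots,b\}$ is maximal for inclusion among the sets $I(g)$, $g\in\Sigma$. Then the leading principal minors of orders $a$ and $b$ do not vanish on $\Sigma$.
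\end{proposition}

\begin{proof}
Minors of order $0$ or $d$ do not vanish. Suppose that the $b\times b$ corner of some $v\in\Sigma$ annihilates a vector $x\neq0$. After a small perturbation, $x_b\neq0$. The matrices whose corner annihilates $x$ form a vector space. It contains the product of the matrix of the transposition $(b,b+1)$ by an upper unipotent matrix, and for this product the other leading minors are nonzero. So we may assume that they are nonzero for $v$. By Gaussian elimination, there are lower and upper unipotent matrices $n^-$, $n^+$ such that $m=n^-vn^+$ is monomial. It has the same leading minors as $v$, so its permutation is $(b,b+1)$.

Let $\gamma'\in\Sigma$ be a diagonal perturbation of $\gamma$ with strictly decreasing positive entries. In
$$ m'=\gamma'^pm\gamma'^p=(\gamma'^pn^-\gamma'^{-p})\,\gamma'^pv\gamma'^p\,(\gamma'^{-p}n^+\gamma'^p), $$
the two outer factors tend to $I$ as $p\to\infty$. They can be absorbed in the first and the last factor $\gamma'$ of the middle product, so $m'\in\Sigma$ for some $p$.

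Let $r$ be a signed cyclic permutation of the axes $a+1,\dots,b$, with determinant $1$. By Lemma \ref{lem-semi}, $r\gamma^nm'\in\Sigma$ for large $n$. This matrix permutes cyclically the axes $a+1,\dots,b+1$ and fixes the other ones. The eigenvalues of the cycle have the same modulus, of order $(\gamma_b^{b-a}\gamma_{b+1})^{n/(b-a+1)}$. The other eigenvalues are of order $\gamma_i^n$, with $i\leq a$ or $i\geq b+2$. So $I(r\gamma^nm')=\{a+1,\dots,b+1\}$ for large $n$, which contradicts maximality. The minor of order $a$ is treated in the same way, with the transposition $(a,a+1)$.
\end{proof}

\section{Analyticity and spectral gaps}\label{sect-gap}

We start with a simple observation, valid in any Banach space.

\begin{remark}\label{rem-simple}
Suppose that $K$ is compact, and let $b_1,\dots,b_m\in U_\epsilon$. For some $\epsilon'<\epsilon$, the sets $\{\|A-b_i\|<\epsilon'\}$ have positive measure. So there is a finitely valued element of $B(A,\epsilon)$ which equals $b_1,\dots,b_m$ on disjoint sets of positive measure. Its other values may be chosen in any set whose closure contains $K$.
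\end{remark}

\begin{theorem}\label{th-gap}
Let $V=\K^d$. Suppose that $U_\epsilon\subset GL_d(\K)$ and that $L_j$ is real analytic on $B(A,\epsilon)$. Then $\chi_j(g)>\chi_{j+1}(g)$ for every $g$ in the semigroup $\Sigma$ generated by $U_\epsilon$.
\end{theorem}

The contradiction in the proof will come from the following computation. We put $\beta=\dim_\R\K$ and $(x)_m=x(x+1)\cdots(x+m-1)$.

\begin{lemma}\label{lem-psi}
Let $1\leq l<q$ and let $X$ be the elementary $q\times q$ matrix $E_{12}$. Let $u$ and the transpose of $f$ represent independent uniform $l$-planes of $\K^q$. Then the Taylor series at $0$ of $\Psi(t)=\E\log|\det(fe^{tX}u)|$ has radius of convergence $2$.
\end{lemma}

\begin{proof}
We have $\Psi(t)-\Psi(0)=\E\log|1+t\Pi_{21}|$, where $\Pi=u(fu)^{-1}f$. This projection has the law of $MPM^{-1}$, where $P$ is a fixed orthogonal projection of rank $l$, and the entries of $M$ are independent with density proportional to $e^{-|z|^2}$ on $\K$. Let $M_1,\dots,M_q$ be the rows of $M$, and $x$ a unit vector annihilated by $M_2,\dots,M_q$. Then $\Pi_{21}=Y/Z$, where $Y=M_2Px$, and $Z=M_1x$ is a Gaussian variable independent of $Y$.

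The line of $x$ is uniform. Given this line, $M_2/\|M_2\|$ is uniform in the unit sphere of its annihilator, and $\|M_2\|$ is independent of both. The component of $Px$ orthogonal to $x$ has squared norm $p(1-p)$, where $p=\|Px\|^2$. Hence
$$ \E|Y|^{2m}=\frac{(\beta q/2)_m\,(\beta/2)_m}{(\beta(q-1)/2)_m}\,\E\big[p^m(1-p)^m\big]. $$
From $2\log|w|=\int_0^\infty(e^{-s}-e^{-s|w|^2})ds/s$ and $\E e^{-s|Z+y|^2}=(1+s)^{-\beta/2}e^{-s|y|^2/(1+s)}$, we obtain
$$ \E\log|Z+y|-\E\log|Z|=\sum_{m\geq1}\frac{(-1)^{m+1}|y|^{2m}}{2m\,(\beta/2)_m},\qquad y\in\K. $$
So, for real $|t|<2$,
$$ \Psi(t)-\Psi(0)=\sum_{m\geq1}\frac{(-1)^{m+1}}{2m}\,\frac{(\beta q/2)_m}{(\beta(q-1)/2)_m}\,\E\big[p^m(1-p)^m\big]\,t^{2m}. $$
The middle ratio grows polynomially in $m$, and the essential supremum of $p(1-p)$ is $1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-gap}]
Suppose that some set $I(g)$ contains $j+1$, and choose it maximal. By Lemma \ref{lem-semi}, after a change of basis, there is $\gamma\in\Sigma$ as in Proposition \ref{prop-minor}, with $a<j<b$. Put $q=b-a$ and $l=j-a$, and write
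$$ \gamma_0=\gamma/\gamma_j=\diag(D_+,I_q,D_-),\qquad\|D_+^{-1}\|<1,\quad\|D_-\|<1. $$
The blocks $D_\pm$ may be absent. By Remark \ref{rem-simple}, $\gamma$ is a product of values of a finitely valued element of $B(A,\epsilon)$. We apply sections \ref{sect-var} and \ref{sect-prop} to this element, with cubes contained in $U_\epsilon$. The semigroup $\Gamma$ of positive multiples of products of elements of $S$ contains $\gamma_0$ in its interior. By Theorem \ref{th-prop}, it preserves the regular pairs on both sides.

Let $O$ be $SO(q)$ if $\K=\R$, and $U(q)$ if $\K=\C$, with its Haar probability. Let $X=E_{12}$, of size $q$. For $y=(y_+,y_-)$, where $y_\pm$ are invertible matrices of the sizes of $D_\pm$, we put
\begin{gather*}
B=\diag\big(y_+^{-1},\,r_1e^{tX}r_2,\,y_-\big),\qquad r_1,r_2\in O,\quad t\in[-1,1],\\
\Theta(t,y)=\log|\det y_+|+\iint_{O\times O}G(B)\,dr_1\,dr_2.
\end{gather*}
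We study $F_n(t,s)=\Theta(t,sD_+^{-n},sD_-^n)$ in each variable separately.

{\em Step 1: extension in $t$.} Fix $R>4$. Since $\gamma$ is a product of centres of cubes, Lemma \ref{lem-base} and Theorem \ref{th-prop} show that $(\gamma_0,\diag(0,cX,0))$ is regular for some $c>0$. Let $\Delta$ be a positive diagonal matrix with $\Delta X\Delta^{-1}=(R/c)X$. We multiply this pair on the left and on the right respectively by
$$ \diag(s^{-1}I,\,r_1e^{tX}\Delta,\,sI)\,\gamma_0^p\qquad\text{and}\qquad\diag(I,\,\Delta^{-1}r_2,\,I)\,\gamma_0^p. $$
By Lemma \ref{lem-semi}, applied to the interior of $\Gamma$, these matrices belong to $\Gamma$ for all $r_1$, $r_2$, $t$ and all $s\in J$, if $p$ is large. So for $n=2p+1$ and $y=(sD_+^{-n},sD_-^n)$, the pairs $(B,R\,\partial_tB)$ are regular. They form a compact set, on which $|\partial_t^kG(B)|\leq R^{-k}k!$ for all large $k$. Thus, for every large odd $n$, the functions $F_n(\cdot,s)$, $s\in J$, extend holomorphically to the disk $|t|<R/2$, with a common bound. This disk contains $\Ell_{R/2}$.

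{\em Step 2: the supports of $\varphi_0$ and $\varphi_0^*$.} Let $u_0$ be the span of the first $j$ axes. The closure of $\Gamma u_0$ carries a stationary probability, so it contains the support of $\varphi_0$. Since $rS\subset U_\epsilon$ for $r$ near $I$, this closure is contained in $\Sigma u_0$. By Proposition \ref{prop-minor}, if $u$ is in the support of $\varphi_0$, then its first $a$ rows have rank $a$, and its first $b$ rows have rank $j$. The same holds for the columns of $f$ in the support of $\varphi_0^*$. Changing the bases of these planes, which only adds a constant to $G$, we may write
$$ u=\begin{pmatrix}I_a&0\\u_1&u_2\\u_3&u_4\end{pmatrix},\qquad
f=\begin{pmatrix}I_a&f_1&f_3\\0&f_2&f_4\end{pmatrix}, $$
where the blocks stay in a compact set on which the $q\times l$ matrix $u_2$ and the $l\times q$ matrix $f_2$ have rank $l$.

{\em Step 3: extension in $s$.} We multiply the first block row of $fBu$ by $y_+$ and take a Schur complement. With $v=e^{tX}r_2u_2$, this gives
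$$ \det y_+\,\det(fBu)=(1+\eta_1)\det(f_2r_1v+\eta_2), $$
where $\eta_1$ and $\eta_2$ are real analytic in all the variables near $y=0$, and vanish for $y=0$. We write the last matrix as $\tilde fv$, with $\tilde f=f_2r_1+\eta_2(v^*v)^{-1}v^*$. Then $\log|\det(\tilde fv)|$ is the sum of the analytic function $\log\|\Lambda^l\tilde f\|$ and of an integrable function of the row space of $\tilde f$, which does not otherwise depend on $y$.

For $y=0$, hence for small $y$, the map sending $r_1$ to this row space is an analytic submersion of $O$ onto a Grassmannian. By integration along its compact fibres, the image of the Haar measure has a density which is real analytic, jointly in the point and in all the parameters. The parameters other than $y$ vary in a compact set. So $\Theta(t,y)$ extends to a bounded function, continuous in $t$ and holomorphic in the real coordinates of $y$, on a complex neighbourhood of $y=0$. Moreover,
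$$ \Theta(t,0)=\Psi(t)+\text{constant}, $$
where $\Psi$ is the function of Lemma \ref{lem-psi}. For large $n$, it follows that $F_n(t,\cdot)$ extends boundedly and holomorphically to $\D$, with $F_n(t,0)=\Theta(t,0)$.

We now apply Lemma \ref{lem-cross} to $F_n$, with one variable $z$ unused. It shows that $\Psi$ extends holomorphically to $\Ell_{(R/2)^\omega}$. Since $R$ is arbitrary, $\Psi$ is entire. This contradicts Lemma \ref{lem-psi}.
\end{proof}

\section{Proofs of the main theorems}\label{sect-proofs}

\begin{proof}[Proof of Theorem \ref{th-main}]
Conditions (ii) and (iii) are equivalent by Proposition \ref{prop-cone}. If (ii) holds with a given $\epsilon$, then it holds for each element of $B(A,\epsilon)$ with a smaller one. So $L_1$ is real analytic on this ball, by Propositions \ref{prop-cone} and \ref{prop-ruelle}.

Conversely, suppose that $L_1$ is real analytic on $B(A,\epsilon)$. Let $b_0,\dots,b_m\in U_\epsilon$ have finite rank. By Remark \ref{rem-simple}, they are taken on disjoint sets by a finitely valued $A'\in B(A,\epsilon)$, all of whose values have finite rank. Write $V=V_0\oplus V_1$, where $V_0$ has finite dimension $d\geq2$ and contains the images of these values, and $V_1$ is closed and contained in their kernels. We view $\mathcal{L}(V_0)$ as a subalgebra of $\mathcal{L}(V)$, and we claim the following.
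\begin{itemize}
\item[($*$)] Let $b_i'\in GL(V_0)$ be close enough to $b_i$. Then $b_0'$ has a simple dominant eigenvalue, and its eigenvectors $u'$, $f'$ satisfy $\langle f',wu'\rangle\neq0$ for every product $w$ of the $b_i'$.
\end{itemize}
Indeed, we can perturb $A'$ so that it takes the values $b_i'$ and all its values lie in $GL(V_0)$. Theorem \ref{th-gap} applies to this random matrix, with $j=1$ and a small radius. So $I(g)=\{1\}$ on the corresponding open semigroup. We then apply Proposition \ref{prop-minor} to a power of $|b_0'|$, which proves ($*$).

By ($*$) with $m=0$, there is an operator $b_0\in U_\epsilon$ of finite rank with a simple dominant eigenvalue. Let $u\in V$ and $f\in V'$ be its eigenvectors, with $\langle f,u\rangle=1$. We show that they satisfy (ii). Otherwise, let $n\geq1$ be minimal such that $\langle f,g_n\cdots g_1u\rangle=0$ for some $g_i\in U_\epsilon$, and put $x_i=g_i\cdots g_1u$. Since the elements of $K$ are approximable, we can write $g_i=a_i+h_i$, with $a_i$ of finite rank and $\operatorname{dist}(a_i,K)+\|h_i\|<\epsilon$. We replace $h_i$ by an operator of rank at most one, of no greater norm, with the same value at $x_{i-1}$. This gives $b_1,\dots,b_n\in U_\epsilon$ of finite rank with $\langle f,b_n\cdots b_1u\rangle=0$.

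Let $V_0$ be associated as above to $b_0,\dots,b_n$. Perturb $b_0,\dots,b_{n-1}$ into elements $b_i'$ of $GL(V_0)$. Then $f'$ is close to the restriction of $f$ to $V_0$, and $x'=b'_{n-1}\cdots b_1'u'$ is close to $x_{n-1}$, which is nonzero by minimality. So the hyperplane $\{g\in\mathcal{L}(V_0):\langle f',gx'\rangle=0\}$ passes close to $b_n$. Since $d\geq2$, invertible maps are dense in this hyperplane. Taking one of them as $b_n'$, we contradict ($*$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-dom}]
We use two characterizations due to Bochi and Gourmelon (\cite{BG09}, Theorems A and B). First, a compact set $K$ of invertible real matrices is dominated of index $j$ if and only if the products over two-sided sequences in $K$ have a dominated splitting with unstable dimension $j$. Second, this happens if and only if there is a subset $\mathcal{M}$ of the projective space which contains the lines of a $j$-plane, misses those of a plane of codimension $j$, and contains the closure of $K\mathcal{M}$ in its interior. In particular, domination is an open condition. Complex matrices are regarded as real ones, with index $2j$.

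Suppose that $K$ is dominated of index $j$. Then a compact neighbourhood of $\Lambda^jK$ is dominated of index $1$. Fix $g$ in it, with leading eigenvectors $u$ and $f$. The transversality of the splitting over the sequence $(\dots,g,g,g_1,\dots,g_n,g,g,\dots)$ says that $\langle f,g_n\cdots g_1u\rangle\neq0$. So $\Lambda^jA$ satisfies (ii), and $L_j$ is real analytic near $A$.

Conversely, suppose that $L_j$ is real analytic on $B(A,\epsilon)$, with $\epsilon$ so small that $U_\epsilon\subset GL_d(\K)$. Let $\Sigma$ be the semigroup generated by $U_\epsilon$. By Lemma \ref{lem-semi}, after a change of basis, it contains an element $\gamma$ as in Proposition \ref{prop-minor}. By Theorem \ref{th-gap}, we have $b=j$. So the leading minor of order $j$ does not vanish on $\Sigma$. Let $\mathcal{M}$ be the set of the lines contained in the planes $v(\K^j\times\{0\})$, $v\in\Sigma$. It is open, and it misses $\{0\}\times\K^{d-j}$. Since $rK\subset U_\epsilon$ for $r$ near $I$, it contains the closure of $K\mathcal{M}$. Hence $K$ is dominated of index $j$.
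\end{proof}

\begin{thebibliography}{ADM26}

\bibitem[ADM26]{ADM26} A. Amorim, M. Dur\~aes and A. Melo, Analyticity of the Lyapunov exponents of random products of matrices, {\em Ergodic Theory Dynam. Systems} 46 (2026), 1653--1679.

\bibitem[ABY10]{ABY10} A. Avila, J. Bochi and J.-C. Yoccoz, Uniformly hyperbolic finite-valued $SL(2,\R)$-cocycles, {\em Comment. Math. Helv.} 85 (2010), 813--884.

\bibitem[AEV23]{AEV23} A. Avila, A. Eskin and M. Viana, Continuity of the Lyapunov exponents of random matrix products, arXiv:2305.06009.

\bibitem[Ben97]{Ben97} Y. Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires, {\em Geom. Funct. Anal.} 7 (1997), 1--47.

\bibitem[BQ16]{BQ16} Y. Benoist and J.-F. Quint, {\em Random walks on reductive groups}, Springer, 2016.

\bibitem[BD22]{BD22} J. Bezerra and P. Duarte, Upper bound on the regularity of the Lyapunov exponent for random products of matrices, arXiv:2208.03575.

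\bibitem[Bir57]{Bir57} G. Birkhoff, Extensions of Jentzsch's theorem, {\em Trans. Amer. Math. Soc.} 85 (1957), 219--227.

\bibitem[BG09]{BG09} J. Bochi and N. Gourmelon, Some characterizations of domination, {\em Math. Z.} 263 (2009), 221--231.

\bibitem[BV05]{BV05} J. Bochi and M. Viana, The Lyapunov exponents of generic volume-preserving and symplectic maps, {\em Ann. of Math.} 161 (2005), 1423--1485.

\bibitem[BDP03]{BDP03} C. Bonatti, L. D\'iaz and E. Pujals, A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources, {\em Ann. of Math.} 158 (2003), 355--418.

\bibitem[CDK26]{CDK26} A. Cai, P. Duarte and S. Klein, Analyticity of the Lyapunov exponents, arXiv:2612.28389.

\bibitem[DD12]{DD12} B. Deroin and R. Dujardin, Random walks, Kleinian groups, and bifurcation currents, {\em Invent. Math.} 190 (2012), 57--118.

\bibitem[Dub08]{Dub08} L. Dubois, Real cone contractions and analyticity properties of the characteristic exponents, {\em Nonlinearity} 21 (2008), 2519--2536.

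\bibitem[Dub09]{Dub09} L. Dubois, Projective metrics and contraction principles for complex cones, {\em J. London Math. Soc.} 79 (2009), 719--737.

\bibitem[H\"or90]{Hor90} L. H\"ormander, {\em The analysis of linear partial differential operators I}, second edition, Springer, 1990.

\bibitem[LeP89]{LeP89} \'E. Le Page, R\'egularit\'e du plus grand exposant caract\'eristique des produits de matrices al\'eatoires ind\'ependantes et applications, {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989), 109--142.

\bibitem[MB20]{MB20} F. Martin-Baillon, Lyapunov exponents and stability properties of higher rank representations, arXiv:2011.00902.

\bibitem[Per91]{Per91} Y. Peres, Analytic dependence of Lyapunov exponents on transition probabilities, in {\em Lyapunov exponents}, Lecture Notes in Math. 1486, Springer, 1991, 64--80.

\bibitem[Rue79]{Rue79} D. Ruelle, Analyticity properties of the characteristic exponents of random matrix products, {\em Adv. Math.} 32 (1979), 68--80.

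\bibitem[Rug10]{Rugh10} H. H. Rugh, Cones and gauges in complex spaces: spectral gaps and complex Perron-Frobenius theory, {\em Ann. of Math.} 171 (2010), 1707--1752.

\bibitem[SMT95]{SMT95} L. San Martin and P. Tonelli, Semigroup actions on homogeneous spaces, {\em Semigroup Forum} 50 (1995), 59--88.

\bibitem[ST85]{ST85} B. Simon and M. Taylor, Harmonic analysis on $SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model, {\em Comm. Math. Phys.} 101 (1985), 1--19.

\end{thebibliography}

\end{document}
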